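\documentclass[11pt]{amsart}
\usepackage{amssymb, microtype}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{cnj}[thm]{Conjecture}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sd}{\smallsetminus}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Ham}{Ham}

\title[The Strong Nearby Lagrangian Conjecture]{The Strong Nearby Lagrangian Conjecture for the Torus and the Klein Bottle}
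\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the space of closed exact Lagrangians in the cotangent bundle of the $2$-torus, or of the Klein bottle, is weakly contractible. For the torus this extends the connectedness theorem of Dimitroglou Rizell, Goodman, and Ivrii to all homotopy groups. More generally, the space of $n$ disjoint homologically nontrivial Lagrangian tori in $T^*\TT^2$ has the weak homotopy type of the space of configurations of $n$ points in the plane. We also show that the Hamiltonian orbit of the Clifford torus in $S^2\times S^2$ is weakly equivalent to $\RP^2\times\RP^2$. The proofs adapt the relative foliations used by Hind and Kerman and by Boustany in the study of Lagrangian packings.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in symplectic topology is to describe the space of all Lagrangian submanifolds of a given kind. The model case is the cotangent bundle $(T^*M,d\lambda)$ of a closed connected manifold. Let $\cE(M)$ be the space of closed connected exact Lagrangian submanifolds of $T^*M$, with the $C^\infty$-topology. Paths in $\cE(M)$ are generated by Hamiltonian isotopies, so Arnold's nearby Lagrangian conjecture asks whether $\cE(M)$ is connected. Its strong form, see for instance \cite{CP}, asks for much more.

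\begin{cnj}[Strong nearby Lagrangian conjecture]\label{cn:strong}
The space $\cE(M)$ is weakly contractible.
\end{cnj}

A counterexample to connectedness in high dimensions was recently announced in \cite{OA}. For surfaces the known results are positive. Eliashberg and Polterovich \cite{EP1} proved the analogous statement for planes in $T^*\RR^2$. For $S^2$ and $\RP^2$ we refer to Hind \cite{Hi}, Coffey \cite{Co}, and Hind, Pinsonnault, and Wu \cite{HPW}. See also \cite{ABH} for a recent extension of the connectedness statement to pinwheels. In the cases of $S^2$ and $\RP^2$ the geodesic flow is periodic, and a symplectic cut replaces the Lagrangian by a symplectic sphere. No such cut exists for the torus, where the following result is known.

\begin{thm}[{Dimitroglou Rizell, Goodman, Ivrii \cite[Theorems B and 7.1]{DRGI}}]\label{t:drgi}
Every element of $\cE(\TT^2)$ is a torus Hamiltonian isotopic to the zero section. Every homologically nontrivial Lagrangian torus in $T^*\TT^2=\TT^2\times\RR^2$ is Hamiltonian isotopic to a flat torus $\TT^2\times\{p\}$.
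\end{thm}

Relative versions of this theorem are proved in \cite{DR}. Our aim is to compute the higher homotopy groups, which these results leave open.

\subsection{Main Results}

Let $\KK$ denote the Klein bottle.

\begin{thm}\label{t:main}
The spaces $\cE(\TT^2)$ and $\cE(\KK)$ are weakly contractible.
\end{thm}

In particular, every closed exact Lagrangian in $T^*\KK$ is Hamiltonian isotopic to the zero section. We do not know of an earlier proof of this special case.

For the torus, Theorem \ref{t:main} comes from a statement about links. Let $\cL_n$ be the space of ordered $n$-tuples of pairwise disjoint, homologically nontrivial Lagrangian tori in $T^*\TT^2$. By Theorem \ref{t:drgi}, each such torus $L$ projects to $\TT^2$ by a homotopy equivalence, and so has an \emph{action class}
\[
a(L)=[\lambda|_L]\in H^1(\TT^2;\RR)=\RR^2 .
\]
Disjoint tori have different action classes. Otherwise Theorem \ref{t:drgi} and a translation would produce a closed exact Lagrangian missing the zero section, contrary to Gromov's theorem \cite[$2.3.B_4''$]{Gro}. Thus $a$ maps $\cL_n$ to the space $\Conf_n(\RR^2)$ of ordered configurations of $n$ distinct points.

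\begin{thm}\label{t:links}
For every $n\geq1$, the map $a\colon\cL_n\to\Conf_n(\RR^2)$ is a weak homotopy equivalence.
\end{thm}

So every such link is Lagrangian isotopic to a union of flat tori, and $\cL_n$ is an aspherical space whose fundamental group is the pure braid group.

Our last result concerns $S^2\times S^2$ with factors of equal area. Let $\cC$ be the space of tori Hamiltonian isotopic to the Clifford torus. Let $\cR\cong\RP^2\times\RP^2$ be the subspace of \emph{round} tori, that is, products of two great circles.

\begin{thm}\label{t:clifford}
The inclusion $\cR\subset\cC$ is a weak homotopy equivalence.
\end{thm}

\begin{cor}\label{c:stab}
The inclusion of $O(2)\times O(2)$ into the group of Hamiltonian diffeomorphisms of $S^2\times S^2$ preserving the Clifford torus is a weak homotopy equivalence.
\end{cor}

\subsection{Commentary}

The strategy comes from the packing arguments of Hind and Kerman \cite{HK} and Boustany \cite{Bo}. They stretch the neck along several tori at once and obtain a relative foliation by spheres in which all the tori are fibered. They then change the symplectic form, by blowing up, inflating along spheres in the complement, and blowing down, until the tori are in standard position. Relative foliations originate in \cite{DRGI}. Inflation is also the tool behind the criterion of Cieliebak and Schwingenheuer \cite{CS} for a single torus to be Hamiltonian isotopic to the Clifford torus. For earlier applications of these foliations to links, see \cite{CDR}.

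We keep both steps, but arrange them so that they can be done in families. We use two relative foliations, and we inflate along all leaves of both at the same time. This amounts to a linear interpolation of symplectic forms, an idea that goes back to Gromov \cite[2.4.A]{Gro}. We also stop stretching at a finite neck length, so that all leaves are smooth spheres and no gluing is needed.

The difficulty is that compactness theorems control each leaf but say nothing about derivatives transverse to the leaves. The main technical step is an estimate for these derivatives. It rests on the fact that a transverse variation of a leaf vanishes nowhere, and so obeys a Harnack inequality on the whole sphere.

The method has two limitations.
\begin{enumerate}
\item It needs two transverse foliations whose leaves break into cylinders near the Lagrangian. It says nothing about surfaces of negative Euler characteristic.
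\item The homotopies in Theorem \ref{t:links} change the action classes. We do not classify links up to Hamiltonian isotopy when $n\geq2$.
\end{enumerate}

\subsection{Organization of the Paper}

Section 2 fixes notation and collects three elementary lemmas. Section 3 sets up the stretched almost complex structures and states Proposition \ref{p:black}, which contains all the analysis. Section 4 deduces the main results from it. Section 5 proves Proposition \ref{p:black}.

\section{Background from Symplectic Topology}

\subsection{Notation and Conventions}

Write $\TT=\RR/\ZZ$. We view the round sphere $S^2$ as $\TT\times[-1,1]$ with each boundary circle collapsed to a pole, and give it the area form $\sigma=dp\wedge dq$ of total area $2$. Put
\[
(X,\omega)=(S^2\times S^2,\sigma\oplus\sigma).
\]
Let $J_0$ be the product complex structure, and let $A_1,A_2\in H_2(X)$ be the classes of the two factors. The \emph{axes} are the four spheres that make up
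\[
Y=\{|p_1|=1\}\cup\{|p_2|=1\}.
\]
They meet in four \emph{corners}. The complement $U=X\sd Y$ is the subset $\TT^2\times(-1,1)^2$ of $T^*\TT^2$.

The involution
\[
\tau(q_1,q_2,p_1,p_2)=(q_1+\tfrac12,-q_2,p_1,-p_2)
\]
of $T^*\TT^2$ has quotient $T^*\KK$. It also defines a holomorphic isometry of $X$, which is a half-turn on each factor. The letter $G$ denotes either the trivial group or $\{\id,\tau\}$.

Our spaces of Lagrangians are locally modeled on convex sets of closed or exact $1$-forms. Continuous families over compact manifolds are therefore homotopic to smooth ones, and all families below are smooth.

\subsection{Splittings}

We use the following results from \cite[2.4.A]{Gro}, see also \cite[Chapter 9]{MS}.

\begin{thm}[Gromov]\label{t:gromov}
For every $\omega$-compatible $J$ on $X$ and $i=1,2$, the $J$-holomorphic spheres in the class $A_i$ form a smooth foliation $\cF_i(J)$, which depends smoothly on $J$. Each leaf of $\cF_1(J)$ meets each leaf of $\cF_2(J)$ exactly once, transversally and positively. Moreover, the inclusion $SO(3)\times SO(3)\subset\Ham(X,\omega)$ is a weak homotopy equivalence.
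\end{thm}

A \emph{splitting} is a diffeomorphism $\Theta=(\pi_1,\pi_2)\colon X\to S^2\times S^2$ that acts trivially on homology and satisfies $\omega\wedge\pi_i^*\sigma>0$ for $i=1,2$. A closed $2$-form $\Omega$ on $X$ is \emph{admissible} if it is cohomologous to $\omega$ and $(1-t)\omega+t\Omega$ is symplectic for all $t\in[0,1]$.

\begin{lem}\label{l:convex}
Let $\Theta$ be a splitting and let $\sigma_1,\sigma_2$ be positive area forms on $S^2$ of total area $2$. Then $\Omega=\Theta^*(\sigma_1\oplus\sigma_2)$ is admissible.
\end{lem}

\begin{proof}
The forms $\omega^2$, $\omega\wedge\Omega$, and $\Omega^2$ are all positive.
\end{proof}

\subsection{Moser's Argument}

Call an admissible form \emph{$Y$-admissible} if it is $G$-invariant, is positive on each axis, and near each corner is a sum of forms pulled back from the two factors. In a family, we require the last condition on a fixed neighborhood of the corners.

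\begin{lem}\label{l:moser}
For each compact family $\Omega_c$ of admissible forms there is a family of diffeomorphisms $\mu_c$ of $X$ with $\mu_c^*\Omega_c=\omega$, such that $\mu_c=\id$ whenever $\Omega_c=\omega$. If the forms are $Y$-admissible, then $\mu_c$ can be chosen $G$-equivariant and isotopic to the identity through diffeomorphisms preserving each axis.
\end{lem}

\begin{proof}
Drop the index $c$ and put $\Omega_t=(1-t)\omega+t\Omega$. Hodge theory gives a primitive $\beta$ of $\Omega-\omega$ depending linearly on $\Omega-\omega$. Let $\mu$ be the time-one map of the vector field $V_t$ defined by $\iota_{V_t}\Omega_t=-\beta$. This proves the first statement.

For the second statement we change $\beta$ by exact forms. Near each corner, $\Omega-\omega$ has a primitive that is the sum of the radial primitives on the two factors. After subtracting the differential of a function supported near the corners, we may assume that $\beta$ equals this primitive on smaller neighborhoods.

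Let $C$ be an axis and $\nu_t$ its $\Omega_t$-orthogonal bundle. Near the corners, $\beta$ vanishes on $\nu_t$. In a fixed thin tubular neighborhood of $C$, take the fiberwise linear function whose differential along $C$ equals $\beta$ on $\nu_t$, and cut it off. The resulting function $f_{C,t}$ vanishes near the other axes. Replace $\beta$ by the average over $G$ of $\beta-\sum_C df_{C,t}$. This form vanishes on each $\nu_t$, so $V_t$ is invariant and tangent to each axis. Every step is smooth in the parameters and gives zero when $\Omega=\omega$.
\end{proof}

\subsection{Product Links}

An embedded circle in $\TT\times\RR$ is \emph{essential} if it is not contractible. A \emph{product link} is an element of $\cL_n$ whose components have the form $\gamma^j\times\delta^j$, where $\gamma^j$ and $\delta^j$ are essential circles. It is \emph{flat} if all its components are flat tori.

\begin{lem}\label{l:csf}
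Every compact family of product links is homotopic, through product links, to a family of flat links. If the components are $\tau$-invariant, they remain so during the homotopy.
\end{lem}

\begin{proof}
Apply the curve shortening flow of the flat cylinder to all the circles at once. By Grayson's theorem \cite{Gra}, an embedded circle stays embedded, and either shrinks to a point in finite time or exists for all time with curvature tending to zero. An essential circle cannot shrink to a point. Its length is bounded, so its tangent direction becomes almost constant, and it eventually becomes the graph of a function $p=f(q)$. Being a graph is an open condition, and by the maximum principle it is preserved by the flow. By compactness there is a time at which all circles in the family are graphs. From then on, deform each function $f$ linearly to its mean value.

Both deformations keep disjoint circles disjoint, the first by the maximum principle and the second because it preserves strict inequalities. Two products $\gamma\times\delta$ and $\gamma'\times\delta'$ are disjoint exactly when $\gamma\cap\gamma'$ or $\delta\cap\delta'$ is empty. So we have a homotopy through links. Both deformations commute with isometries of the cylinder, which gives the last statement.
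\end{proof}

\section{Initial Setup}

\subsection{Two Kinds of Families}

We treat two situations together.
\begin{enumerate}
\item[(L)] $B$ is a sphere, and $L_b=(L_b^1,\dots,L_b^n)$, $b\in B$, is a family in $\cL_n$ contained in $\{|p_1|,|p_2|<1/4\}\subset U$. Either $G$ is trivial, or $G=\{\id,\tau\}$, $n=1$, and each $L_b$ is $G$-invariant.
\item[(C)] $B$ is a closed disk of positive dimension, and $L_b$ is a family in $\cC$ that is round for all $b$ in a collar $B_0$ of $\partial B$. Here $G$ is trivial.
\end{enumerate}

We first choose coordinates $Q=(Q_1,Q_2)\colon L\to\TT^2$ on each torus $L$ of the family. Give $L$ the metric induced from $X$. In case (L), let $Q_i=q_i+h_i$, where $h_i$ is the unique function of mean zero for which $dq_i+dh_i$ is harmonic.

In case (C), recall that the mod $2$ count of holomorphic disks of Maslov index $2$ through a point of a monotone torus, in a given relative class, is invariant under Hamiltonian isotopy \cite{EP2}. For the Clifford torus exactly four classes have nonzero count. They form two pairs, with sums $A_1$ and $A_2$. The boundaries of these pairs define, up to signs, a basis $e_1,e_2$ of $H_1(L)$ for every $L\in\cC$. On a round torus these are the classes of the two factors. Since $B$ is a disk, we can fix the signs, and choose functions $Q_i\colon L_b\to\TT$, smooth in $b$, whose differentials are the harmonic forms dual to this basis.

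On a Riemannian $2$-torus, harmonic $1$-forms are constant in flat conformal coordinates. So $Q$ is a diffeomorphism in both cases. It depends smoothly on $b$ and is $G$-equivariant. In both cases, $e_i$ will denote the class of the $Q_i$-circle.

\subsection{Stretched Almost Complex Structures}

The usual construction of a Weinstein neighborhood, by the exponential map followed by Moser's argument, involves no choices. We thus get $\delta>0$ and disjoint symplectic charts
\[
\{(Q,\hat P)\in T^*\TT^2:|\hat P|<2\delta\}\to X
\]
around the components of $L_b$. They are smooth in $b$ and $G$-equivariant, and they are product charts when $L_b$ is round. In case (L) we take $\delta$ so small that their images lie in $\{|p_1|,|p_2|<1/2\}$.

Fix a smooth function $\rho\colon[0,\infty)\to[1,\infty)$ with
\[
\rho=1\text{ near }0,\qquad \rho(r)=r\text{ for }r\geq2,\qquad 0\leq\rho'\leq1 .
\]
Following \cite{DRGI}, define almost complex structures on $T^*\TT^2$ and on $T^*\TT^2\sd\TT^2$, respectively, by
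\[
J_{\mathrm{std}}\,\partial_{Q_i}=-\rho(|P|)\,\partial_{P_i},\qquad J_{\mathrm{cyl}}\,\partial_{Q_i}=-|P|\,\partial_{P_i}.
\]
For $0<\epsilon<\delta/2$ we use the rescaled coordinates $P=\hat P/\epsilon$ in each chart, so that $\omega=\epsilon\,dP\wedge dQ$. Let $J_{b,\epsilon}$ be the compatible almost complex structure on $X$ that equals $J_{\mathrm{std}}$ in the coordinates $(Q,P)$ on $\{|\hat P|\leq\delta\}$ and equals $J_0$ outside the charts. In between, we interpolate the associated metrics with a fixed cutoff function of $|\hat P|$ and apply the polar decomposition.

On $\{|\hat P|\geq2\epsilon\}$ and outside the charts, $J_{b,\epsilon}$ does not depend on $\epsilon$. Letting $\epsilon\to0$ stretches the neck along $L_b$, and we write $J_b$ for the limiting structure on $X\sd L_b$. When $L_b$ is round, $J_{b,\epsilon}$ preserves the tangent planes of both factors of $X$, so its foliations are the product foliations.

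\subsection{The Black Box}

In each chart let
\[
K_r=\{|P_1|\leq r,\ |P_2|\leq r\},
\]
and regard $T^*\TT^2$ as the product of the annuli with coordinates $(Q_1,P_1)$ and $(Q_2,P_2)$. The next proposition says that on $K_1$ the two foliations are $C^1$-close to the product foliations.

\begin{prp}\label{p:black}
For all small $\epsilon$ and each chart there is a smooth family of $G$-equivariant maps
\[
w_b=(w_1,w_2)\colon K_1\to T^*\TT^2,\qquad b\in B,
\]
with the following properties:
\begin{enumerate}
\item $w_2$ is locally constant along the leaves of $\cF_1(J_{b,\epsilon})$, and $w_1$ is locally constant along the leaves of $\cF_2(J_{b,\epsilon})$.
\item As $\epsilon\to0$, the map $w_b$ converges in $C^1$ to the inclusion, uniformly in $b$.
\item In case (C), the map $w_b$ is the inclusion for $b\in B_0$.
\end{enumerate}
\end{prp}

The proof is given in Section 5.

\section{Proofs of the Main Results}

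\subsection{Straightening}

We first turn every torus of the family into a product of two circles, by a diffeomorphism that is not symplectic.

\begin{prp}\label{p:straight}
There is a family of splittings $\Theta_{b,t}$, for $(b,t)\in B\times[0,1]$, such that $\Theta_{b,1}=\id$ and $\Theta_{b,0}$ maps each component of $L_b$ to a product of two embedded circles. In case (L), the $\Theta_{b,t}$ are $G$-equivariant, preserve each axis, and are product maps on a fixed neighborhood of the corners. In case (C), we have $\Theta_{b,t}=\id$ for $b\in B_0$.
\end{prp}

\begin{proof}
Fix a small $\epsilon$. Interpolating metrics gives $G$-invariant compatible structures $J_{b,\epsilon,t}$ running from $J_{b,\epsilon}$ at $t=0$ to $J_0$ at $t=1$. By Theorem \ref{t:gromov}, the leaf spaces of $\cF_2$ and $\cF_1$ form two smooth $S^2$-bundles over $B\times[0,1]$, on which $G$ acts. Over $B\times\{1\}$ they are the first and second factors of $X$.

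We extend this identification by parallel transport in $t$, using $G$-invariant connections. In case (L) the axes are leaves for all parameters, and we choose connections for which these leaves are parallel. In case (C) the foliations over $B_0\times[0,1]$ are the product foliations, and we use the trivial connections there. Sending a point to the pair of leaves through it now defines $G$-equivariant diffeomorphisms
\[
\Psi_{b,t}\colon X\to S^2\times S^2,\qquad \Psi_{b,1}=\id .
\]
They are splittings, because the fibers of their components are holomorphic for a compatible structure. In case (L) they preserve each axis. They are also product maps on $\{|p_1|,|p_2|\geq1/2\}$, since the leaves through this set are those of $J_0$. In case (C) they are the identity for $b\in B_0$.

Now work in one chart. By (2) of Proposition \ref{p:black}, the map $w_b$ is an embedding whose image contains $K_{3/4}$. By (1), on $K_{3/4}$ we have
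\[
\Psi_{b,0}\circ w_b^{-1}=\kappa_1\times\kappa_2
\]
for two maps $\kappa_i$ from an annulus to $S^2$. These maps are embeddings, since their product is one.

Let $\theta(P)$ be a fixed $G$-invariant cutoff function, equal to $1$ on $K_{1/2}$ and supported in the interior of $K_{3/4}$. The difference $w_b^{-1}-\id$ is a $C^1$-small map to $\RR^4$, so
\[
\chi_{b,s}=\id+s\,\theta\,(w_b^{-1}-\id),\qquad s\in[0,1],
\]
is a $G$-equivariant diffeomorphism that is $C^1$-close to the identity. Do this in every chart and extend by the identity to $X$.

Write $\Psi_{b,0}\circ\chi_{b,s}=(\pi_1,\pi_2)$. On $K_1$ the kernel of $d\pi_i$ is close to one of the two coordinate planes, so $\omega$ is nondegenerate on it. Hence $\omega\wedge\pi_i^*\sigma$ vanishes nowhere for any $s$, and it is positive for $s=0$. Thus $\Psi_{b,0}\circ\chi_{b,s}$ is a splitting for every $s$. For $s=1$ it equals $\kappa_1\times\kappa_2$ on $K_{1/2}$, and so maps the torus $\{P=0\}$ to a product of circles.

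The family $\Theta_{b,t}$ is obtained by following $\Psi_{b,0}\circ\chi_{b,s}$ from $s=1$ to $s=0$, and then $\Psi_{b,t}$ from $t=0$ to $t=1$. By (3) of Proposition \ref{p:black}, it is the identity over $B_0$ in case (C).
\end{proof}

Put $\Pi_b=\Theta_{b,0}(L_b)$, and suppose that we are given families $\sigma_{1,b},\sigma_{2,b}$ of area forms of total area $2$. Set $\Omega_{b,t}=\Theta_{b,t}^*(\sigma_{1,b}\oplus\sigma_{2,b})$. Consider the two consecutive paths of pairs
\begin{equation}\label{e:path}
\big((1-t)\omega+t\,\Omega_{b,0},\ L_b\big),\qquad \big(\Omega_{b,t},\ \Theta_{b,t}^{-1}(\Pi_b)\big),\qquad t\in[0,1].
\end{equation}
Together they run from $(\omega,L_b)$ to $(\sigma_{1,b}\oplus\sigma_{2,b},\Pi_b)$. By Lemma \ref{l:convex}, all the forms are admissible. A product of circles is Lagrangian for every split form, so in each pair the submanifold is Lagrangian for the form. Applying Lemma \ref{l:moser} to the whole family, we may replace each pair $(\Omega,L)$ by the $\omega$-Lagrangian submanifold $\mu^{-1}(L)$.

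\subsection{Proof of Theorems \ref{t:links} and \ref{t:main}}

Let $\cL$ be either $\cL_n$ or the space $\cL_1^\tau$ of $\tau$-invariant elements of $\cL_1$. Let $\cL_{\mathrm{flat}}\subset\cL$ be the subspace of flat links. We claim that every map from a sphere to $\cL$ is freely homotopic to a map into $\cL_{\mathrm{flat}}$.

After scaling the cotangent fibers, we are in case (L). Take $\sigma_{1,b}=\sigma_{2,b}=\sigma$ in \eqref{e:path}. The forms there are then $Y$-admissible, by Proposition \ref{p:straight}. So Lemma \ref{l:moser} turns \eqref{e:path} into a homotopy from $L_b$ to $\Pi_b$ through $G$-invariant Lagrangian links in $U$. The components stay homologically nontrivial. Hence the circles that make up $\Pi_b$ are essential, and Lemma \ref{l:csf} completes the proof of the claim.

The action class identifies $\cL_{\mathrm{flat}}$ with $\Conf_n(\RR^2)$ in the first case, and with the line $\RR\times\{0\}$ in the second. It therefore defines a retraction $a\colon\cL\to\cL_{\mathrm{flat}}$, which is surjective on homotopy groups. By the claim it is bijective on path components. Suppose that $f\colon S^k\to\cL$ has $a\circ f$ null-homotopic. By the claim, $f$ is freely homotopic to a map $g$ into $\cL_{\mathrm{flat}}$. Then $g=a\circ g\simeq a\circ f$, so $f$ is null-homotopic. Thus $a$ is a weak equivalence. This proves Theorem \ref{t:links}, and shows that $\cL_1$ and $\cL_1^\tau$ are weakly contractible.

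By Theorem \ref{t:drgi}, we have $\cE(\TT^2)=\{L\in\cL_1:a(L)=0\}$. Translating $L$ by $-a(L)$ retracts $\cL_1$ onto $\cE(\TT^2)$. It also retracts $\cL_1^\tau$ onto the space $\cE(\TT^2)^\tau$ of invariant exact tori. So both of these spaces are weakly contractible.

Finally, the preimage in $T^*\TT^2$ of an element of $\cE(\KK)$ is closed, exact, and $\tau$-invariant. It is connected, since two elements of $\cE(\TT^2)$ have the same action class and so cannot be disjoint. Conversely, an invariant exact torus descends to an exact Lagrangian in $T^*\KK$. Hence $\cE(\KK)\cong\cE(\TT^2)^\tau$, and Theorem \ref{t:main} follows. \qed

\subsection{Proof of Theorem \ref{t:clifford} and Corollary \ref{c:stab}}

Both $\cC$ and $\cR$ are connected. So it is enough to deform a family as in case (C) into $\cR$, keeping it fixed over $\partial B$. Write $\Pi_b=\gamma_{1,b}\times\gamma_{2,b}$. These circles are great circles for $b\in B_0$.

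By Smale's theorem \cite{Sm}, the inclusion of the space of great circles into the space of all embedded circles in $S^2$ is a weak equivalence. So there are homotopies $\gamma_{i,b,t}$, starting at $\gamma_{i,b}$, ending at families of great circles, and stationary near $\partial B$. We may take them to be constant near $t=1$.

For a given circle, the area forms that give area $1$ to both sides form a convex set, and such forms can be chosen smoothly for nearby circles. A partition of unity therefore gives forms $\sigma_{i,b,t}$ that are bisected by $\gamma_{i,b,t}$ and equal $\sigma$ for $b\in\partial B$ and for $t=1$. Use $\sigma_{i,b}=\sigma_{i,b,0}$ in \eqref{e:path}, and continue with the third path
\[
\big(\sigma_{1,b,t}\oplus\sigma_{2,b,t},\ \gamma_{1,b,t}\times\gamma_{2,b,t}\big),\qquad t\in[0,1].
\]
Lemma \ref{l:moser} turns these three paths into a homotopy of Lagrangian tori in $(X,\omega)$. It runs from $L_b$ to a family of round tori and is stationary over $\partial B$.

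It remains to see that this homotopy lies in $\cC$. In every pair on the second and third paths, the relative area class is half the Maslov class. Indeed, the relative homology of a product torus is generated by four disks of Maslov index $2$, and these have area $1$. The same identity holds at both ends of the first path, and hence along it by linearity. So for each $b$ we have a Lagrangian isotopy with constant relative area class. Since $H_1(X)=0$, it is generated by a Hamiltonian isotopy. This proves Theorem \ref{t:clifford}.

For Corollary \ref{c:stab}, compare the fibrations $SO(3)\times SO(3)\to\cR$ and $\Ham(X,\omega)\to\cC$ given by acting on the Clifford torus. The inclusion of total spaces is a weak equivalence by Theorem \ref{t:gromov}, and so is the inclusion of bases. The same therefore holds for the fibers. \qed

\section{Proof of the Black Box}

We construct $w_2$ from the foliation $\cF_1$. The construction of $w_1$ is the same with the indices exchanged.

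\subsection{Limit Buildings}

Take sequences $\epsilon_k\to0$ and $b_k\to b$, and points $x_k\to x$ in the set $K_1$ of one chart. Let $u_k$ be the leaf of $\cF_1(J_{b_k,\epsilon_k})$ through $x_k$, with that point marked. After applying diffeomorphisms that converge to the identity, we may assume that the charts do not depend on $k$. We measure derivatives with a metric that equals $|dQ|^2+\rho(|P|)^{-2}|dP|^2$ on $\{|\hat P|\leq\delta\}$ and is independent of $k$ elsewhere. These metrics and the structures $J_{b_k,\epsilon_k}$ have uniformly bounded geometry.

We use the compactness theorem of \cite{BEH} and \cite{CM} in the following form, see also \cite[Section 2]{DRGI}. A subsequence of the $u_k$ converges to a connected, possibly nodal, building of genus zero in the class $A_1$. It has a top level in $(X\sd L_b,J_b)$, middle levels in copies of $(T^*\TT^2\sd\TT^2,J_{\mathrm{cyl}})$, and a bottom level in copies of $(T^*\TT^2,J_{\mathrm{std}})$. The punctures are asymptotic to lifts of closed geodesics and are matched in pairs. The nonconstant top level curves have positive areas, with sum $2$.

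The convergence is $C^\infty$ on compact subsets of the domain of each curve. Each matched pair of punctures corresponds to a long cylinder in the domain of $u_k$. Away from its two ends, $u_k$ is uniformly $C^\infty$-close there to cylinders over closed orbits. In our situation the bottom level contains a curve through $x$.

We also need a consequence of the local adjunction formula, see \cite{Mc} and \cite[Appendix E]{MS}. If embedded pseudoholomorphic curves in a $4$-manifold converge in $C^\infty_{\mathrm{loc}}$, together with their almost complex structures, to a curve that is not multiply covered, then the limit is immersed.

Call the sets $\{Q_2=\text{const},\ P_2=\text{const}\}$ \emph{standard cylinders}. They are holomorphic for $J_{\mathrm{std}}$ and for $J_{\mathrm{cyl}}$. In a middle level, we also give this name to each of the two halves of a set with $P_2=0$.

\begin{lem}\label{l:building}
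The building has no nodes. It is a chain of cylinders with a top level plane at each end. All its curves are immersed, and each curve below the top level is an isomorphism onto a standard cylinder.
\end{lem}

\begin{proof}
Cutting at a node would split the building into two closed parts of positive area. This is impossible, because $\omega$ takes even values on $H_2(X)$. So the curves of the building are the vertices of a tree, and none of them is closed. The leaves of this tree are planes. They lie in the top level, since closed geodesics on $\TT^2$ are not contractible. Once we know that there are at most two planes, the tree is a chain and all other curves are cylinders.

\medskip
\noindent\textsc{Step 1:} \emph{The top level in case (L).} Each component of $L_b$ is $\pi_1$-injective in $U$, so every plane meets $Y$. The class $A_1$ has intersection number $2$ with $\{|p_1|=1\}$ and $0$ with $\{|p_2|=1\}$. By positivity of intersections there are exactly two planes. Each meets $\{|p_1|=1\}$ once, and there are no other intersections with $Y$. The boundary of each plane is therefore homologous in $U$ to a meridian of $\{|p_1|=1\}$, so it has class $\pm e_1$. Following the chain, we see that all asymptotic orbits have class $\pm e_1$.

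The planes are not multiply covered, since their orbits are simple. A multiply covered cylinder with simple orbits would be a double cover of a plane, and its two ends would have the same class. The top level cylinders lie in $U$, so their ends have opposite classes. Hence no top level curve is multiply covered.

\medskip
\noindent\textsc{Step 2:} \emph{The top level in case (C).} Every class in $H_2(X,L_b)$ has integral area. So the top level consists of exactly two planes, each of area $1$, and neither is multiply covered. All asymptotic orbits have class $\pm\beta$ for one nonzero class $\beta\in H_1(L_b)$.

\medskip
\noindent\textsc{Step 3:} \emph{The lower levels.} Let $u$ be a cylinder in a lower level, with orbits in the classes $\pm\beta$, where $\beta=e_1$ in case (L). Let $dQ_\perp$ be a constant unit $1$-form on $\TT^2$ annihilating $\beta$, and let $P_\perp$ be the conjugate momentum. The planes of the $\beta$-direction and of the perpendicular direction are both complex. Therefore
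\[
d\big(\arctan(P_\perp)\,dQ_\perp\big)=\frac{dP_\perp\wedge dQ_\perp}{1+P_\perp^2}
\]
is nonnegative on complex lines, and vanishes on a complex line only if $dP_\perp$ and $dQ_\perp$ both do. At the punctures, the $Q$-components of the loops of $u$ converge in $C^1$ to geodesics in the direction of $\beta$. By Stokes' theorem the integral of this form over $u$ is zero. So $Q_\perp$ and $P_\perp$ are constant on $u$, and $u$ is an unbranched cover of its image. If $\beta=\pm e_1$, it is an isomorphism onto a standard cylinder.

\medskip
\noindent\textsc{Step 4:} \emph{In case (C) we have $\beta=\pm e_1$.} Steps 2 and 3 apply to all sequences as above. Hence the following holds for every small $\epsilon$, every $b\in B$, and every $x\in K_1$. The intersection of the leaf through $x$ with $\{|P|\leq2\}$ has an annulus as its component through $x$, and this annulus is transverse to $\{|P|=2\}$. For fixed $\epsilon$, the class of its core circle, up to sign, is then locally constant on the connected space $B\times K_1$. This class is $\pm e_1$ for $b\in B_0$, where the foliation is the product foliation. So it is $\pm e_1$ everywhere. For large $k$, the annulus of $u_k$ has class $\pm\beta$, so $\beta=\pm e_1$.

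\medskip
Finally, the top level curves are immersed, because they are limits of embedded curves and are not multiply covered.
\end{proof}

By Lemma \ref{l:building}, for small $\epsilon$ the leaf through any $x\in K_1$ contains a graph
\[
(Q_2,P_2)=g_x(Q_1,P_1),\qquad Q_1\in\TT,\quad |P_1|\leq2,
\]
passing through $x$. As $\epsilon\to0$, the function $g_x$ converges in $C^\infty$ to the constant $(Q_2(x),P_2(x))$, uniformly in $b$ and $x$. We define
\begin{equation}\label{e:w}
w_2(x)=\int_0^1 g_x(Q_1,0)\,dQ_1 ,
\end{equation}
where the almost constant $\TT$-valued component is averaged using a lift to $\RR$. The map $w_2$ is smooth in $(b,x)$, is $G$-equivariant, and is locally constant along leaves. It converges in $C^0$ to the projection $(Q_2,P_2)$, and it equals this projection for $b\in B_0$ in case (C). Only the convergence of $dw_2$ remains to be proved.

\subsection{Transverse Variations}

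We return to the sequence $u_k$. Let $\xi_k\to\xi$ be unit vectors at $x_k$ in the span of $\partial_{Q_2}$ and $\partial_{P_2}$. Moving $x_k$ in the direction $\xi_k$ moves the leaf, and the derivative of this motion is a section $v_k$ of the normal bundle $N_k$ of $u_k$. Since the leaves are the fibers of a submersion, \emph{$v_k$ vanishes nowhere}. Since they are holomorphic, $v_k$ solves the linearized Cauchy--Riemann equation in $N_k$. Along the graph of $g_{x_k}$ we identify $N_k$ with the span of $\partial_{Q_2}$ and $\partial_{P_2}$. Then $v_k$ is the derivative of $g_x$ with respect to $x$ in the direction $\xi_k$.

\begin{lem}\label{l:winding}
For large $k$, the section $v_k$ has winding number zero with respect to $\partial_{Q_2}$ along the $Q_1$-circles of the graph.
\end{lem}

\begin{proof}
For $0<r\leq1/10$, restrict $g_{x_k+r\xi_k}-g_{x_k}$ to the circle $\{P_1=P_1(x_k)\}$. (Lemma \ref{l:building} holds with the same proof for points of $K_{11/10}$.) This is a loop in $\RR^2$. It avoids the origin, because two graphs lying in leaves of a foliation are equal or disjoint. Its winding number is therefore independent of $r$. For $r=1/10$ and large $k$ the loop is close to the constant $\xi_k/10$, so the winding number is zero. Dividing by $r$ and letting $r\to0$ gives the claim.
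\end{proof}

Choose two points in the domain of $u_k$ that converge to points of the two planes. Identify their complement conformally with the cylinder $\CC/i\ZZ$, with coordinate $\zeta=s+it$, so that the marked point is $\zeta=0$. Each cylinder of the building is then a $C^\infty_{\mathrm{loc}}$-limit of translates of $u_k$. Without translation, the limit is the standard cylinder through $x$.

\begin{lem}\label{l:harnack}
After passing to a subsequence, there are trivializations of $N_k$ over the whole sphere, given by $\partial_{Q_2}$ on any fixed compact subset of $\CC/i\ZZ$ for large $k$, in which $v_k=e^{f_k}$ and
\[
|f_k(\zeta_1)-f_k(\zeta_2)|\leq C\qquad\text{whenever }|s_1-s_2|\leq1 .
\]
The constant $C$ is independent of $k$.
\end{lem}

\begin{proof}
By Lemma \ref{l:building}, the domain of $u_k$ is a chain of pieces of two alternating kinds, and their number is independent of $k$. On a piece of the first kind, $u_k$ converges smoothly to a compact part of an immersed top level curve. The first and last pieces are disks of this kind. A piece of the second kind is a long cylinder mapped into a chart. On it, $u_k$ has uniformly bounded derivatives, $|du_k|$ is bounded below, and the tangent planes are close to those of the standard cylinders. In particular $\partial_{Q_2}$ is uniformly transverse to $u_k$ there.

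On each piece of the second kind we use a frame $e^{2\pi imt}\partial_{Q_2}$ of $N_k$, with $m\in\ZZ$. On each piece of the first kind we use frames that converge to a frame of the normal bundle of the limit. Starting from the first disk, we choose the integers $m$ one at a time so that consecutive frames can be matched. These integers depend only on the limit building. The frame extends over the last disk because $N_k$ has degree $A_1\cdot A_1=0$.

We obtain global frames with uniformly bounded norms, inverse norms, and covariant derivatives. Since $v_k$ vanishes nowhere, we can write $v_k=e^{f_k}$ for a smooth function $f_k\colon S^2\to\CC$. In particular $v_k$ has winding number zero in this frame along every circle. By Lemma \ref{l:winding}, we must then have $m=0$ on the piece containing $\zeta=0$.

In these frames the linearized equation has the form $\bar\partial v_k=\mathcal A_kv_k$, where $\mathcal A_k$ is a $(0,1)$-form with values in the real linear endomorphisms of $\CC$. It is uniformly bounded in the flat metric of the cylinder. On the two disks it is even bounded in a smooth metric on the disk, which is a stronger condition. Hence
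\[
|\partial f_k/\partial\bar\zeta|\leq C_0
\]
on all of $\CC/i\ZZ$, with $C_0$ independent of $k$.

Put $z=e^{2\pi\zeta}$. The Cauchy--Pompeiu formula on the sphere gives
\[
|f_k(\zeta_1)-f_k(\zeta_2)|=\frac1{2\pi}\left|\int_{S^2}\bar\partial f_k\wedge\frac{(z_1-z_2)\,dz}{(z-z_1)(z-z_2)}\right| .
\]
As a multiple of $d\zeta$, the kernel has simple poles at $\zeta_1$ and $\zeta_2$. When $|s_1-s_2|\leq1$, it is $O(e^{-2\pi|s-s_1|})$ for $|s-s_1|\geq2$. Its $L^1$-norm on the cylinder is therefore bounded by a universal constant, and the estimate follows.
\end{proof}

\begin{lem}\label{l:constant}
A subsequence of the $v_k$ converges in $C^\infty_{\mathrm{loc}}$ to the constant section $\xi$ along the standard cylinder through $x$.
\end{lem}

\begin{proof}
We have $v_k(0)=\xi_k$. By Lemma \ref{l:harnack}, the $v_k$ are locally uniformly bounded above and below. By elliptic regularity, a subsequence converges to a solution
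\[
v=\alpha\,\partial_{Q_2}+\eta\,\partial_{P_2}
\]
of the linearized equation along the standard cylinder, with $v(0)=\xi$. After a translation of $\zeta$, and a change of sign if needed, this cylinder is parametrized by $t=Q_1$ and $dP_1/ds=\rho$. Here $\rho=\rho(|P|)$ depends only on $s$, and $|\rho_s/\rho|\leq\sup\rho'\leq1$. The linearized equation reads
\begin{equation}\label{e:cr}
\eta_s=\rho\,\alpha_t,\qquad \eta_t=-\rho\,\alpha_s .
\end{equation}

In the complex frame $\partial_{Q_2}$, the section $v$ is the function $F=\alpha-i\eta/\rho$. By Lemma \ref{l:harnack}, we have $F=e^f$, where $f$ is single-valued and has oscillation at most $C$ on every circle $\{s=\text{const}\}$. Equation \eqref{e:cr} gives
\[
F_s+iF_t=i\,\frac{\rho_s}{\rho}\,\frac{\eta}{\rho},\qquad\text{so that}\qquad |f_s+if_t|\leq1 .
\]
Integrating over $t$ shows that the mean of $f$ over a circle is $1$-Lipschitz in $s$. Therefore
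\begin{equation}\label{e:growth}
|\alpha|\leq|F|\leq C'e^{|s|}.
\end{equation}

By \eqref{e:cr}, we have $(\rho\alpha_s)_s+\rho\alpha_{tt}=0$. Let $y(s)$ be the coefficient of $\cos(2\pi lt)$ or of $\sin(2\pi lt)$ in the Fourier series of $\alpha$, where $l\geq1$. Then
\[
y''+\frac{\rho_s}{\rho}\,y'=4\pi^2l^2y .
\]
By \eqref{e:growth}, the quotient $y/\cosh 2s$ tends to zero as $|s|\to\infty$. If $y$ is not identically zero, then after a change of sign this quotient has a positive maximum $M$. At the point where it is attained,
\[
y=M\cosh2s,\qquad y'=2M\sinh2s,\qquad y''\leq4M\cosh2s .
\]
The equation then gives $4\pi^2l^2\leq6$, which is false. So $\alpha$ depends only on $s$.

Now \eqref{e:cr} shows that $\eta_s=0$ and that $\eta_t=-\rho\alpha_s$ is independent of $t$. As $\eta$ is periodic in $t$, it follows that $\eta_t=0$ and $\alpha_s=0$. Hence $v$ is constant.
\end{proof}

\subsection{Conclusion of the Proof}

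Differentiating \eqref{e:w} shows that $dw_2(x_k)\xi_k$ is the mean of $v_k$ over the circle $\{P_1=0\}$ of the graph. By Lemma \ref{l:constant}, it converges to $\xi$ along a subsequence. The sequences $\epsilon_k$, $b_k$, $x_k$, and $\xi_k$ were arbitrary. So $dw_2$ converges uniformly to the identity on the span of $\partial_{Q_2}$ and $\partial_{P_2}$.

Moreover, $dw_2$ vanishes on the tangent planes of the leaves, and these converge uniformly to the span of $\partial_{Q_1}$ and $\partial_{P_1}$. Thus $w_2$ converges in $C^1$ to the projection $(Q_2,P_2)$, uniformly in $b$. The same argument applied to $\cF_2$ gives $w_1$, and Proposition \ref{p:black} is proved. \qed

\end{document}
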